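\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}

\title{Magnetic bags and monopoles of large charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every smoothly bounded compact region in $\R^3$ of unit capacity is a magnetic bag, that is, a rescaled limit of $\SU(2)$ monopoles whose charge tends to infinity. This was conjectured by Bolognesi, and proved for the round ball by Taubes. More generally, for any compact simple gauge group with maximal symmetry breaking, we determine all large charge limits of the Higgs field: they are exactly the Coulomb potentials that stay in the Weyl chamber. The proof treats the Bogomolny equation as an equation of harmonic map type.
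\end{abstract}

\maketitle

\section{Introduction}

Monopoles, the finite energy solutions of the Bogomolny equation $F_A=*d_A\Phi$ on $\R^3$, are classified by rational maps (see \cite{Don84} and \cite{Jar}). This classification says little about the fields themselves when the charge is large. For the group $\SU(2)$, Bolognesi \cite{Bol} proposed that a tightly packed monopole of large charge resembles a \emph{magnetic bag}: the Higgs field vanishes inside a closed surface, and outside it is abelian with harmonic norm. Taubes proved that this occurs for a round sphere. We normalize $|\Phi|^2=-2\tr\Phi^2$, so that a monopole of mass one and charge $N$ has $|\Phi|=1-N/|x|+o(1/|x|)$, and state his result in qualitative form.

\begin{thm}[Taubes, \cite{Tau14}]\label{thm:taubes}
There are $\SU(2)$ monopoles $(A_N,\Phi_N)$ of mass one and charge $N$ such that $|\Phi_N|(Nx)$ converges to $\max(0,1-1/|x|)$ as $N\to\infty$.
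\end{thm}

The \emph{magnetic bag conjecture} (\cite{Bol}, see also \cite{Har} and \cite{HPS}) asserts that the sphere can be replaced by any closed surface, dilated to the right size. Evidence for it comes from the monopole wall \cite{Ward}, from the Platonic monopoles \cite{LW}, and from the Nahm transform \cite{Har,HPS}. Manton \cite{Man} argued that the charge can also be spread through a volume. To our knowledge the conjecture has remained open for general surfaces. In this article we prove it, and we find all the large charge limits for every simple gauge group.

\medskip

For a positive measure $\mu$ on $\R^3$ we write
\[U^\mu(x)=\int\frac{d\mu(x')}{|x-x'|}.\]
A compact set $K$ of capacity one carries an equilibrium measure $\mu_K$, which is a probability measure on $\partial K$ with $U^{\mu_K}\le1$. We call $K$ \emph{regular} if $U^{\mu_K}$ is continuous and equals $1$ on $K$. A compact region with smooth boundary is regular, whatever its topology, and exactly one of its dilates has capacity one.

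\begin{thm}\label{thm:bag}
Let $K\subset\R^3$ be a regular compact set of capacity one. For all large $N$ there is an $\SU(2)$ monopole $(A_N,\Phi_N)$ of mass one and charge $N$ such that
\[|\Phi_N|(Nx)\longrightarrow 1-U^{\mu_K}(x)\quad\text{uniformly on }\R^3.\]
Under the rescaling $x\mapsto x/N$, the zeros of $\Phi_N$ accumulate only on $\partial K$, and the measures $N^{-1}|d_{A_N}\Phi_N|^2dx$ converge to $|\nabla U^{\mu_K}|^2dx$.
\end{thm}

The general statement needs some notation, which is discussed further in \S2.1. Let $G$ be a compact, simple, simply connected group with Lie algebra $\fg$. Fix a maximal torus with Lie algebra $\mathfrak t$, simple roots $\alpha_1,\dots,\alpha_\ell$, and the closed Weyl chamber $\fa^+\subset\fa=i\mathfrak t$. The \emph{profile} of a Higgs field is the function $v_\Phi:\R^3\to\fa^+$ that is pointwise conjugate to $-2i\Phi$. A monopole has \emph{mass} $m$ if $v_\Phi\to m$ at infinity. Throughout, $m$ is a fixed interior point of $\fa^+$, so the charge is an $\ell$-tuple of non-negative integers. For positive measures $\mu=(\mu_1,\dots,\mu_\ell)$, put
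\begin{equation}\label{eq:vmu}
v_\mu=m-\sum_{a=1}^\ell U^{\mu_a}\,\alpha_a^\vee .
\end{equation}

\begin{thm}\label{thm:main}
Let $N_1,\dots,N_\ell$ be non-negative integers depending on $N$, with $N_a/N\to n_a<\infty$ as $N\to\infty$. Let $\mathcal K$ be the set of those functions $v_\mu$ with $\mu_a(\R^3)\le n_a$ that take values in $\fa^+$ almost everywhere.
\begin{itemize}
\item[(i)] If $(A_N,\Phi_N)$ are monopoles of mass $m$ and charge $(N_1,\dots,N_\ell)$, then a subsequence of the functions $v_{\Phi_N}(Nx)$ converges in $L^1_{\loc}$ to an element of $\mathcal K$.
\item[(ii)] Conversely, for every $v\in\mathcal K$ there are such monopoles, for all large $N$, with $v_{\Phi_N}(Nx)\to v(x)$ in $L^1_{\loc}$.
\end{itemize}
\end{thm}

For $\SU(2)$, the limits of $|\Phi_N|(Nx)$ are thus exactly the functions $1-U^\mu$ with $\mu(\R^3)\le1$ and $U^\mu\le1$. For example, a compact set can carry the whole limiting charge if and only if its capacity is at least one. Manton's ball of uniform density occurs if and only if its radius is at least $3/2$.

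\medskip

Part (i) is elementary potential theory. The rest depends on a gluing theorem whose constants do not involve the number of monopoles (Theorem \ref{thm:glue}). The classical gluing theorems \cite{JT,Tau81} require a separation that depends on this number.

Our method comes from the work of Gupta and Sau \cite{GS} on equivariant harmonic maps to $\mathbb H^3$. They assemble an initial map from exact solutions, interpolating between these at the cost of an exponentially decaying tension field. They then absorb the tension by adding a bounded barrier to the distance function, which is otherwise subharmonic. For $\SU(2)$, the Bogomolny equation is also an equation for a map to $\mathbb H^3$, and it differs from the harmonic map equation by a first order term. This point of view, and the solution of the equation by exhaustion, go back to Donaldson \cite{Don92} and Jarvis \cite{Jar}.

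As in \cite{Tau14}, we start from a large number of Dirac monopoles. They define an exact solution that runs along a geodesic over each vertical line, and is singular on the lines through the monopoles. On those lines the map goes deep into a cusp, so that the singularity can be removed with exponentially decaying tension. Each monopole then contributes to the barrier only a fixed multiple of its own Coulomb potential. The sum of these is bounded, however large the charge is. We do not invert a linearized operator, and we do not need the exact monopole of charge one.

\medskip

The estimates of \cite{Tau14} for the sphere are quantitative, whereas Theorem \ref{thm:bag} gives no rate of convergence. The spacing of $N$ points on a surface suggests the following, which we do not prove.

\begin{conj}
\emph{If $\partial K$ is smooth, the monopoles in Theorem \ref{thm:bag} can be chosen so that the uniform error is $O(N^{-1/2})$.}
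\end{conj}

\section{Preliminaries}

\subsection{Monopoles and their profiles}

Let $\varpi_a$ be the fundamental weights, so that $\varpi_a(\alpha_b^\vee)=\delta_{ab}$. Let $W_a$ be the corresponding unitary representations of $G$, and put $W=\bigoplus W_a$ and $D=\dim W$. We regard the complexification $G_\C$ as a subgroup of $\mathrm{SL}(W)$. The function
\[\varphi_a=\varpi_a(v_\Phi)\]
is the largest eigenvalue of $-2i\Phi$ on $W_a$, and $v_\Phi=\sum\varphi_a\alpha_a^\vee$. For $\SU(2)$ we have $\varphi_1=|\Phi|$, and mass one means $m=\alpha_1^\vee$.

\begin{defn}[Monopole, charge]
A \emph{monopole of mass $m$} is a smooth solution of $F_A=*d_A\Phi$ on $\R^3$ with $\int|d_A\Phi|^2<\infty$, such that $v_\Phi\to m$ uniformly at infinity. Outside a compact set, the $\varphi_a$-eigenspace of $-2i\Phi$ in $W_a$ is then a line bundle. The \emph{charge} $N_a$ is the absolute value of its degree on a large sphere.
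\end{defn}

We use three standard facts about potentials (see \cite{Lan}). First, a superharmonic function $f$ on $\R^3$ that tends to zero at infinity equals $U^\nu$, where $\nu=-\Delta f/4\pi$. Second, by monotone convergence,
\begin{equation}\label{eq:mass}
\nu(\R^3)=\lim_{R\to\infty}\frac{2R}{3}\cdot\frac1{|B_R|}\int_{B_R}U^\nu .
\end{equation}
Third, if measures of bounded mass converge vaguely, then their potentials converge in $L^1_{\loc}$.

\begin{lem}\label{lem:profile}
Let $F_A=*d_A\Phi$ on $\R^3$.
\begin{itemize}
\item[(i)] Each $\varphi_a$ is subharmonic, and $\Delta|\Phi|^2=2|d_A\Phi|^2$.
\item[(ii)] If $v_\Phi\to m$ at infinity, then $\varphi_a=\varpi_a(m)-U^{\nu_a}$ for a positive measure $\nu_a$.
\item[(iii)] If $(A,\Phi)$ is a monopole of mass $m$, then $\nu_a(\R^3)=N_a$.
\end{itemize}
\end{lem}

\begin{proof}
The Bianchi identity gives $d_A^*d_A\Phi=0$, and hence the formula for $\Delta|\Phi|^2$. In the radial gauge centered at $x_0$, it says that $\Delta\Phi(x_0)=0$. Let $u\in W_a$ be a unit eigenvector for $\varphi_a(x_0)$. The function $\langle-2i\Phi u,u\rangle$ touches $\varphi_a$ from below at $x_0$, and has zero Laplacian there. As $x_0$ is arbitrary, $\varphi_a$ is subharmonic. This proves (i), and (ii) follows.

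For (iii), let $u$ be a local unit section of the eigenline bundle. Near infinity the eigenvalue $\varphi_a$ is uniformly separated from the others. So the projected connection has curvature
\[\langle F_Au,u\rangle+O(|d_A\Phi|^2)=\tfrac i2*d\varphi_a+O(|d_A\Phi|^2).\]
Integrate over the spheres $\partial B_R$, along a sequence $R\to\infty$ for which $\int_{\partial B_R}|d_A\Phi|^2\to0$. Since $\int_{\partial B_R}*d\varphi_a=4\pi\nu_a(B_R)$, the claim follows.
\end{proof}

\subsection{The Bogomolny equation as an equation for a metric}

Write $x=(z,y)\in\C\times\R$, and let $E$ be a holomorphic principal $G_\C$-bundle over $\C$, pulled back to $\R^3$. By a \emph{frame} we mean a local holomorphic trivialization over $\C$, so frames do not depend on $y$. A \emph{metric} is given in each frame by a smooth map $H$ to $\exp(i\fg)\cong G_\C/G$, and transforms by $H\mapsto g^*Hg$. It defines a Hermitian metric $|u|_H^2=u^*Hu$ on the bundle associated with $W$, and on its tensor powers.

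\begin{defn}[Tension]
Put $B_z=H^{-1}\partial_zH$ and $B_y=H^{-1}\partial_yH$. The \emph{tension} of $H$ is
\[\tau(H)=4\,\partial_{\bar z}B_z+\partial_yB_y .\]
It is $H$-self-adjoint and transforms by conjugation. We write $\|\tau(H)\|$ for its operator norm on $W$ with respect to $H$.
\end{defn}

The same formulas make sense for any Hermitian metric on a holomorphic vector bundle. If $H=e^\Psi$ with $\Psi$ valued in $\fa$, then $\tau(H)=\Delta\Psi$.

A metric determines a $G$-connection $A$ and a Higgs field $\Phi$ by
\begin{equation}\label{eq:fields}
\nabla_{\bar z}=\partial_{\bar z},\qquad\nabla_z=\partial_z+B_z,\qquad\nabla_y=\partial_y+\tfrac12B_y,\qquad\Phi=-\tfrac i2B_y .
\end{equation}
With $z=x_1+ix_2$ and $y=x_3$, we compute
\[F_{23}+iF_{31}=-i\,\partial_{\bar z}B_y=2\nabla_{\bar z}\Phi,\qquad F_{12}-\nabla_y\Phi=\tfrac i2\tau(H).\]
So the Bogomolny equation is equivalent to $\tau(H)=0$. We write $v_H$ for the profile of the Higgs field in \eqref{eq:fields}. It is conjugate to $-B_y$.

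For a vector $u$ that is constant in some frame, direct differentiation gives
\begin{equation}\label{eq:boch}
\begin{split}
\Delta|u|_H^2&=4|B_zu|_H^2+|B_yu|_H^2+\langle\tau(H)u,u\rangle_H,\\
\big|\nabla|u|_H^2\big|^2&=4|\langle B_zu,u\rangle_H|^2+\langle B_yu,u\rangle_H^2 .
\end{split}
\end{equation}

The following lemma takes the place of the subharmonicity of the distance between two harmonic maps.

\begin{lem}\label{lem:comp}
Let $H$ and $H_0$ be metrics with $\tau(H)=0$, and let $T=\tr_W(H_0^{-1}H)$. Then $T\ge D$ and
\begin{equation}\label{eq:logT}
\Delta\log T\ge-\|\tau(H_0)\| .
\end{equation}
If $\Lambda^{-1}H_0\le H\le\Lambda H_0$, then there is a constant $c=c(G,\Lambda)>0$ such that
\begin{equation}\label{eq:T}
\Delta T\ge c\,|v_H-v_{H_0}|^2-\|\tau(H_0)\|\,T .
\end{equation}
\end{lem}

\begin{proof}
Since $\det(H_0^{-1}H)=1$, we have $T\ge D$. Give $\mathrm{End}(W)$ the Hermitian metric $|X|^2=\tr(H_0^{-1}X^*HX)$, so that $T=|\mathrm{id}|^2$. For this metric, the operators $B_z$, $B_y$ and $\tau$ are
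\[X\mapsto B_zX-XB_z^0,\qquad X\mapsto B_yX-XB_y^0,\qquad X\mapsto-X\tau(H_0),\]
where the superscript refers to $H_0$. Now \eqref{eq:boch} and the Cauchy--Schwarz inequality give \eqref{eq:logT}, and also
\[\Delta T\ge|B_y-B_y^0|^2-\|\tau(H_0)\|\,T.\]

Fix $a$. In $W_a$, take an $H_0$-orthonormal eigenbasis $e_j$ of $-B_y^0$ and an $H$-orthonormal eigenbasis $f_k$ of $-B_y$. Let the eigenvalues be $b_1^0\ge b_2^0\ge\cdots$ and $b_1\ge b_2\ge\cdots$. Then
\[|B_y-B_y^0|^2\ge\sum_{j,k}(b_k-b_j^0)^2\,|\langle e_j,f_k\rangle_H|^2 .\]
If $b_1^0\ge b_1$ we keep the terms with $j=1$, and otherwise those with $k=1$. In either case the sum is at least $\Lambda^{-1}(b_1-b_1^0)^2$. Since $b_1-b_1^0=\varpi_a(v_H-v_{H_0})$, this proves \eqref{eq:T}.
\end{proof}

\subsection{Two analytic results}

We use the following theorem of Donaldson \cite[Theorem 1]{Don92}. On a holomorphic vector bundle over a compact K\"ahler manifold with non-empty boundary, every Hermitian metric given along the boundary extends uniquely to one whose curvature has zero contraction with the K\"ahler form.

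\begin{prop}\label{prop:dir}
Let $H_0$ be a metric over a closed ball $\overline B_R\subset\R^3$. There is a metric $H$ over $\overline B_R$ with $\tau(H)=0$ that agrees with $H_0$ on the boundary.
\end{prop}

\begin{proof}
Apply Donaldson's theorem to the bundle associated with $W$ over the flat manifold $\overline B_R\times S^1$. The complex coordinates are $z$ and $y+is$, where $s$ is the coordinate on $S^1$. By uniqueness the solution $H$ does not depend on $s$, so it satisfies $\tau(H)=0$.

It remains to see that $H$ takes values in $\exp(i\fg)$. Let $u$ be a $G_\C$-invariant tensor on $W$. Both $u$ and the invariant dual tensor $\langle\cdot,u\rangle$ define global sections that are constant in every frame. By \eqref{eq:boch}, their squared norms $\langle Hu,u\rangle$ and $\langle H^{-1}u,u\rangle$ are subharmonic. On the boundary both are equal to $|u|^2$. Hence
\[|H^{1/2}u-H^{-1/2}u|^2=\langle Hu,u\rangle+\langle H^{-1}u,u\rangle-2|u|^2\le0,\]
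and so $Hu=u$. A reductive group is the stabilizer of its invariant tensors \cite[Proposition 3.1]{Del}. So $H$ lies in $G_\C$, and being positive it lies in $\exp(i\fg)$.
\end{proof}

The next estimate is essentially due to Bando and Siu \cite{BS}. We include the short proof.

\begin{lem}\label{lem:int}
Suppose that $\tau(H)=0$ on a ball of radius $\rho$, and that $\Lambda^{-1}\le H\le\Lambda$ there in some frame. Then on the concentric ball of radius $\rho/2$, the derivatives of $H$ of each order $k$ are bounded in terms of $G,\Lambda,\rho$ and $k$.
\end{lem}

\begin{proof}
The equation reads $\Delta H=4\,\partial_{\bar z}H\,H^{-1}\partial_zH+\partial_yH\,H^{-1}\partial_yH$. By elliptic regularity it suffices to bound $|dH|$ on interior balls. If there were no such bound, rescaling at points where $|dH|$ times the distance to the boundary is maximal would produce a non-constant solution on $\R^3$ with $\Lambda^{-1}\le H\le\Lambda$.

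For this solution and any constant vector $u$, the function $u^*Hu$ is bounded and subharmonic. Its averages over $B_R$ therefore tend to its supremum. So the averages of $H$ tend to a matrix $H_\infty$ with $H\le H_\infty$ everywhere. The averages of $\tr(H_\infty-H)\ge0$ tend to zero, so $H\to H_\infty$ along some sequence of points, and $\det H_\infty=1$. Since $H\le H_\infty$ and $\det H=1$, we get $H\equiv H_\infty$, a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{thm:bag} and \ref{thm:main}}

\subsection{A uniform gluing theorem}

A \emph{configuration} $P$ is a finite set of points $p_i=(z_i,y_i)$, each labelled by a simple root $\beta_i$. We write
\[\zeta_i=z-z_i,\qquad t_i=y-y_i,\qquad r_i=|x-p_i|,\qquad v_P=m-\sum_i\frac{\beta_i^\vee}{r_i}.\]
Thus $v_P$ is the function \eqref{eq:vmu} for unit point masses at the $p_i$.

\begin{defn}[Admissible configuration]\label{def:adm}
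Let $\epsilon,L>0$. We say that $P$ is \emph{$(\epsilon,L)$-admissible} if the following hold.
\begin{itemize}
\item[(a)] We have $|z_i-z_j|\ge4$ for $i\ne j$, and $\sum_i(1+|z-z_i|)^{-1}\le L$ for all $z\in\C$.
\item[(b)] If $x=(z,y)$ and $z_i$ is nearest to $z$ among the points $z_j$, then
\[\alpha\Big(m-\sum_{j\ne i}\frac{\beta_j^\vee}{r_j}\Big)\ge\epsilon\quad\text{for every simple root }\alpha .\]
\end{itemize}
\end{defn}

Put $R_0=3+4/\epsilon$. Since $\alpha(\beta_i^\vee)\le2$, condition (b) gives
\begin{equation}\label{eq:dom}
\alpha(v_P(x))\ge\epsilon/2\quad\text{for all simple }\alpha,\text{ whenever }\dist(x,P)\ge R_0 .
\end{equation}

\begin{thm}\label{thm:glue}
Let $P$ be $(\epsilon,L)$-admissible, with $N_a$ points labelled $\alpha_a$. Then there is a monopole of mass $m$ and charge $(N_1,\dots,N_\ell)$ such that
\begin{equation}\label{eq:L2}
\int_{\R^3}|v_\Phi-v_P|^2\le C\,\#P,
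\end{equation}
\begin{equation}\label{eq:sup}
|v_\Phi(x)-v_P(x)|\le C\,\big(\log\dist(x,P)\big)^{-1/4}\quad\text{whenever }\dist(x,P)\ge C .
\end{equation}
The constant $C$ depends only on $G$, $m$, $\epsilon$ and $L$.
\end{thm}

The proof occupies \S\S3.2--3.4. In those subsections all constants depend only on $G,m,\epsilon,L$, and on the number of derivatives taken.

\subsection{Defining the initial metric $H_0$}

\subsubsection{The abelian solution}
The function $\log(r_i+t_i)$ is harmonic off the downward ray from $p_i$. Its $y$-derivative is $1/r_i$ and its gradient is $O(1/|\zeta_i|)$. By harmonicity,
\begin{equation}\label{eq:der}
|\nabla^k\log(r_i+t_i)|\le C\,|\zeta_i|^{-k}\qquad(k\ge1).
\end{equation}
Put
\[\Psi=-y\,m+\sum_i\log(r_i+t_i)\,\beta_i^\vee .\]
Then $e^\Psi$ is a metric of zero tension on the trivial bundle over $\C\setminus\{z_i\}$, and $-\partial_y\Psi=v_P$.

Fix $i$, and drop the index from $\zeta,t,r$ and $\beta$. On the cylinder $Z_i=\{|\zeta|<2\}$, the function $h=\Psi-\log(r+t)\beta^\vee$ is smooth and harmonic. By \eqref{eq:der} and condition (a), its derivatives of every positive order are bounded. Write
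\[h-h(p_i)=\eta\,\beta^\vee+h^\perp,\qquad\text{where }\beta(h^\perp)=0 .\]
The real function $\eta$ is harmonic and vanishes at $p_i$. Condition (b) gives $\partial_t\eta\le-\epsilon/2$. Define
\[w_+=\log(r+t)+\eta,\qquad w_-=\log(r-t)-\eta .\]
Then $w_++w_-=\log|\zeta|^2$. On the part of $Z_i$ where $\pm t\ge1$, the function $w_\pm$ is harmonic, its derivatives of positive order are bounded, and
\begin{equation}\label{eq:decay}
e^{w_\pm}\le C(1+|t|)\,e^{-\epsilon|t|/2}\le C'e^{-\epsilon|t|/4}.
\end{equation}

\subsubsection{The bundle}
Let $\iota:\mathrm{SL}_2(\C)\to G_\C$ be the homomorphism associated with $\beta$, chosen to commute with taking adjoints. Its image commutes with $h^\perp$. We extend the trivial bundle over $z_i$ by gluing in a trivial bundle over the disk $|\zeta|<2$, using the transition function
\[g_i=e^{-h(p_i)/2}\;\iota\begin{pmatrix}1&1/\zeta\\0&1\end{pmatrix}.\]
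These disks are disjoint, and doing this for each $i$ defines $E$.

In the frame over the disk, our metric is $g_i^*e^\Psi g_i=e^{h^\perp}\iota(M_\infty)$, where $M_\infty$ is the following Hermitian form in $(X_1,X_2)\in\C^2$:
\begin{equation}\label{eq:Minf}
\begin{split}
M_\infty&=e^{w_+}|X_1+X_2/\zeta|^2+e^{-w_+}|X_2|^2\\
&=e^{w_-}|X_1-Y/\zeta|^2+e^{-w_-}|Y|^2,\qquad Y=X_2+\zeta X_1 .
\end{split}
\end{equation}
The two expressions agree because $e^{w_++w_-}=|\zeta|^2$. Note that $(X_1,Y)$ is also a unimodular holomorphic frame.

\subsubsection{Removing the singularity}
The first expression in \eqref{eq:Minf} is suited to $t>0$, and the second to $t<0$. In each, the pole occurs only in the term with an exponentially small coefficient, and we cut it off. Let $\chi(\zeta)$ be a smooth function, equal to $0$ for $|\zeta|\le1/2$ and to $1$ for $|\zeta|\ge1$. Set
\[M_+=e^{w_+}|X_1+\chi X_2/\zeta|^2+e^{-w_+}|X_2|^2,\qquad M_-=e^{w_-}|X_1-\chi Y/\zeta|^2+e^{-w_-}|Y|^2 .\]
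The form $M_\pm$ has determinant one, is smooth off the ray $\{\zeta=0,\ \pm t\le0\}$, and equals $M_\infty$ for $|\zeta|\ge1$.

Fix once and for all a partition of unity $\kappa_+,\kappa_-,\kappa_0$ on $\R^3$, subordinate to the open sets
\[\{\pm t>-2\}\setminus\{\zeta=0,\ \pm t\le0\}\qquad\text{and}\qquad\{|\zeta|<3/2,\ |t|<2\}.\]
Let $M$ be the positive multiple of $\kappa_+M_++\kappa_-M_-+\kappa_0I$ that has determinant one. It is smooth on $Z_i$. It equals $M_\infty$ for $|\zeta|\ge3/2$, and equals $M_\pm$ for $\pm t\ge2$.

We define $H_0=e^{h^\perp}\iota(M)$ on each $Z_i$, in the frame over the disk, and $H_0=e^\Psi$ elsewhere. This is a smooth metric over all of $\R^3$.

\begin{lem}\label{lem:H0}
The metric $H_0$ has the following properties.
\begin{itemize}
\item[(i)] For every $x_0\in\R^3$ there is a frame in which $H_0$, $H_0^{-1}$ and all their derivatives are uniformly bounded on $B(x_0,1/4)$.
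\item[(ii)] We have $\|\tau(H_0)\|\le\Theta$, where $\Theta=C\sum_ie^{-\epsilon|t_i|/4}\,\mathbf 1_{Z_i}$.
\item[(iii)] We have $v_{H_0}(x)=v_P(x)$ whenever $\dist(x,P)\ge R_0$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose first that $|\zeta_i(x_0)|\ge7/4$ for all $i$. On the ball we then have $H_0=e^\Psi$, so the tension vanishes. The derivatives of $\Psi$ are bounded there by \eqref{eq:der} and condition (a). Changing the frame by the constant $e^{-\Psi(x_0)/2}$ gives (i).

Otherwise the ball lies in some $Z_i$. The factor $e^{h^\perp}$ is handled in the same way. It commutes with $\iota(M)$ and contributes $\Delta h^\perp=0$ to the tension, so it suffices to consider $M$. If $|t(x_0)|\le3$, then $M$ and $M^{-1}$ are bounded with all their derivatives, because $\eta$ is. This gives (i) and (ii) at such points.

If $t(x_0)\ge3$, put $w_0=w_+(x_0)$, and use the frame $X_1'=e^{w_0/2}X_1$, $X_2'=e^{-w_0/2}X_2$. Then
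\[M=e^{w_+-w_0}\,\big|X_1'+e^{w_0}\chi X_2'/\zeta\big|^2+e^{w_0-w_+}|X_2'|^2 .\]
In every $C^k$ norm on the ball, this differs by $O(e^{w_0})$ from the diagonal metric with entries $e^{\pm(w_+-w_0)}$. The diagonal metric has bounded derivatives and zero tension. So (i) and (ii) follow from \eqref{eq:decay}. The case $t(x_0)\le-3$ is identical, using $w_-$ and $(X_1,Y)$.

For (iii), observe that $M_\pm$ is obtained from the diagonal metric with entries $e^{w_\pm},e^{-w_\pm}$ by a change of basis that does not depend on $y$. Also $\partial_yw_-=-\partial_yw_+$. Hence on $Z_i\cap\{|t|\ge2\}$, the operator $H_0^{-1}\partial_yH_0$ is conjugate to
\[\partial_yh^\perp+(\partial_yw_+)\beta^\vee=-v_P.\]
Outside the cylinders it equals $-v_P$. By \eqref{eq:dom}, $v_P(x)$ lies in $\fa^+$ when $\dist(x,P)\ge R_0$, and (iii) follows.
\end{proof}

\subsection{The barrier}

Let $\mathcal F=\frac1{4\pi}U^{\Theta\,dx}$, so that $\Delta\mathcal F=-\Theta$ in the sense of distributions. The $i$-th term of $\Theta$ is bounded and decays exponentially in $r_i$. Its potential is therefore at most $C/(1+r_i)$. By condition (a),
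\begin{equation}\label{eq:F}
0\le\mathcal F\le C\sum_i\frac1{1+r_i}\le CL .
\end{equation}
This is the reason our estimates are independent of the charge.

\begin{prop}\label{prop:exist}
There is a metric $H$ over $\R^3$ with $\tau(H)=0$ and
\begin{equation}\label{eq:bar}
D\le\tr(H_0^{-1}H)\le D\,e^{\mathcal F}.
\end{equation}
Moreover $C^{-1}H_0\le H\le CH_0$, and $v_H$ is bounded and Lipschitz with uniform constants.
\end{prop}

\begin{proof}
Let $H_R$ be the solution on $B_R$ given by Proposition \ref{prop:dir}, and let $T_R=\tr(H_0^{-1}H_R)$. By \eqref{eq:logT} and Lemma \ref{lem:H0}(ii), the function $\log(T_R/D)-\mathcal F$ is subharmonic. It is non-positive on $\partial B_R$, so $H_R$ satisfies \eqref{eq:bar}.

The eigenvalues of $H_0^{-1}H_R$ have product one, and by \eqref{eq:F} they are bounded above. Hence $C^{-1}H_0\le H_R\le CH_0$. In the frames of Lemma \ref{lem:H0}(i), Lemma \ref{lem:int} now bounds all derivatives of $H_R$ away from $\partial B_R$. A subsequence converges smoothly on compact sets as $R\to\infty$. The limit $H$ satisfies the same bounds, and these give the assertion about $v_H$.
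\end{proof}

\subsection{Estimates for the Higgs field}

Let $(A,\Phi)$ be the solution of the Bogomolny equation defined by $H$, so that $v_\Phi=v_H$. Put $\mathcal E=|v_H-v_{H_0}|^2$.

\begin{lem}\label{lem:energy}
We have $U^{\mathcal E\,dx}\le C\mathcal F$. In particular $\int_{\R^3}\mathcal E\le C\,\#P$, and \eqref{eq:L2} holds.
\end{lem}

\begin{proof}
Let $T=\tr(H_0^{-1}H)$, let $C_1=De^{\sup\mathcal F}\ge T$, and put $S=T-D-C_1\mathcal F$. By \eqref{eq:T},
\[\Delta S\ge c\,\mathcal E-\Theta T+C_1\Theta\ge c\,\mathcal E .\]
By \eqref{eq:F} and \eqref{eq:bar} we have $|S|\le C\mathcal F$, so $S$ tends to zero at infinity. Thus $-S$ is the potential of $\Delta S/4\pi$, which proves the first claim. Multiplying it by $|x|$ and letting $x\to\infty$, we obtain the second from \eqref{eq:F} and Fatou's lemma.

Finally, $v_{H_0}-v_P$ vanishes outside the balls $B(p_i,R_0)$. Inside them it is at most $C+C/\dist(x,P)$, by condition (a) and Lemma \ref{lem:H0}(i). Its squared $L^2$ norm is therefore at most $C\,\#P$, and \eqref{eq:L2} follows.
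\end{proof}

The estimate \eqref{eq:L2} alone would allow further monopoles to appear far from $P$. The weighted estimate in Lemma \ref{lem:energy} rules this out.

\begin{lem}\label{lem:point}
The estimate \eqref{eq:sup} holds.
\end{lem}

\begin{proof}
Let $\dist(x_0,P)=2R$, with $R\ge R_0$ large, and fix $a$. On $B(x_0,R)$ we have $v_{H_0}=v_P$, and $\varpi_a(v_P)$ is harmonic. So $f=\varphi_a-\varpi_a(v_P)$ is subharmonic there, and it is uniformly Lipschitz. By Lemma \ref{lem:energy} and \eqref{eq:F},
\begin{equation}\label{eq:weight}
\int_{B(x_0,R)}\frac{f^2}{|x-x_0|}\,dx\le C .
\end{equation}
The average of $f^2$ on this ball is thus $O(R^{-2})$. The mean value inequality gives $f\le C_2/R$ on $B(x_0,R/2)$.

Put $g=C_2/R-f$, a non-negative superharmonic function on $B(x_0,R/2)$. Let $\bar g(s)$ be its average over the sphere of radius $s$ about $x_0$. By \eqref{eq:weight},
\[\int_0^{R/2}\bar g(s)^2\,s\,ds\le C .\]
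The function $s\,\bar g(s)$ is concave and non-negative on $(0,R/2)$. Hence $s\,\bar g(s)\ge\frac12\rho\,\bar g(\rho)$ whenever $0<\rho\le1\le s\le R/4$. Inserting this in the integral gives
\[\big(\rho\,\bar g(\rho)\big)^2\log(R/4)\le C.\]
The Lipschitz bound gives $g(x_0)\le\bar g(\rho)+C\rho$. Taking $\rho=(\log R)^{-1/4}$, we conclude that $0\le g(x_0)\le C(\log R)^{-1/4}$. So $|f(x_0)|$ satisfies a bound of the same form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glue}]
It remains to check that $(A,\Phi)$ is a monopole with the stated mass and charge. By \eqref{eq:sup}, $v_\Phi\to m$ at infinity. Lemma \ref{lem:profile}(ii) then gives $\varphi_a=\varpi_a(m)-U^{\nu_a}$. By \eqref{eq:L2}, the function
\[U^{\nu_a}-\sum_{\beta_i=\alpha_a}\frac1{r_i}\]
is square integrable, so its average over $B_R$ is $O(R^{-3/2})$. By \eqref{eq:mass}, $\nu_a(\R^3)=N_a$.

By Lemma \ref{lem:profile}(i), the function $|m|^2-|v_\Phi|^2$ is the potential of a positive multiple of $|d_A\Phi|^2dx$. It is at most $C\sum_aU^{\nu_a}$, because $v_\Phi$ is bounded. So \eqref{eq:mass} shows that the energy is finite. Lemma \ref{lem:profile}(iii) now identifies the charge.
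\end{proof}

\subsection{Passing to the limit}

Let $N_a$ and $n_a$ be as in Theorem \ref{thm:main}. We call $\mu=(\mu_a)$ \emph{tame} if $\mu_a=n_af_a\,dx$, where each $f_a$ is a bounded probability density with compact support, and if $\inf_{\R^3}\alpha(v_\mu)>0$ for every simple root $\alpha$. We write $\Sigma_\mu$ for the union of the supports of the $f_a$. The following lemma is proved in the Appendix.

\begin{lem}\label{lem:disc}
Let $\mu$ be tame. There are $\epsilon,L>0$ and, for all large $N$, an $(\epsilon,L)$-admissible configuration $P_N$ with $N_a$ points labelled $\alpha_a$, such that:
\begin{itemize}
\item[(i)] the sets $N^{-1}P_N$ accumulate only on $\Sigma_\mu$;
\item[(ii)] $v_{P_N}(Nx)\to v_\mu(x)$ in $L^1_{\loc}$, and uniformly outside any neighborhood of $\Sigma_\mu$.
\end{itemize}
\end{lem}

\begin{prop}\label{prop:tame}
Let $\mu$ be tame. For all large $N$ there are monopoles of mass $m$ and charge $(N_1,\dots,N_\ell)$ such that $v_{\Phi_N}(Nx)\to v_\mu(x)$ in $L^1_{\loc}$, and uniformly outside any neighborhood of $\Sigma_\mu$. The zeros of $\Phi_N(Nx)$ accumulate only on $\Sigma_\mu$.
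\end{prop}

\begin{proof}
Apply Theorem \ref{thm:glue} to $P_N$. After rescaling, \eqref{eq:L2} says that $v_{\Phi_N}(Nx)-v_{P_N}(Nx)$ has $L^2$ norm $O(1/N)$. Outside a fixed neighborhood of $\Sigma_\mu$, this difference is $O((\log N)^{-1/4})$ by \eqref{eq:sup}. Both convergence statements now follow from Lemma \ref{lem:disc}. The statement about zeros follows from the uniform convergence, since $v_\mu$ is bounded away from zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) By Lemma \ref{lem:profile}, we have $v_{\Phi_N}(Nx)=v_{\mu^N}(x)$, where $\mu_a^N$ is $N^{-1}$ times the push-forward of $\nu_a$ under $x\mapsto x/N$. This measure has mass $N_a/N$. Along a subsequence it converges vaguely to a measure $\mu_a$ of mass at most $n_a$. Then $v_{\mu^N}\to v_\mu$ in $L^1_{\loc}$, and $v_\mu\in\fa^+$ almost everywhere because $\fa^+$ is closed.

(ii) The topology of $L^1_{\loc}$ is metrizable. By Proposition \ref{prop:tame} and a diagonal argument, it suffices to approximate a given $v_\mu\in\mathcal K$ by the functions $v_{\mu'}$ of tame families $\mu'$.

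Let $\rho_\delta$ be a standard mollifier. The measures $(1-\delta)\,\mu_a*\rho_\delta$ have bounded integrable densities, and the corresponding function \eqref{eq:vmu} is
\[\delta m+(1-\delta)\,v_\mu*\rho_\delta .\]
Every simple root $\alpha$ is at least $\delta\alpha(m)>0$ on its values, and it tends to $v_\mu$ in $L^1_{\loc}$ as $\delta\to0$.

Now restrict these measures to a ball $B_R$. Add to each a constant density on $B_R$, so as to make its mass exactly $n_a$. The potential of a density $f$ is at most $C\|f\|_\infty^{1/3}\|f\|_1^{2/3}$. So for fixed $\delta$, both operations change the potentials by amounts that tend to zero uniformly as $R\to\infty$. For large $R$ we obtain the required tame family. (If $n_a=0$, any $f_a$ will do.)
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bag}]
Here $\ell=1$, $N_1=N$ and $m=\alpha_1^\vee$. Put $v=1-U^{\mu_K}$. Let $\mu^\delta$ be obtained from $\mu_K$ by pushing forward under $x\mapsto(1+\delta)x$ and then convolving with $\rho_\delta$. This is a probability measure with $U^{\mu^\delta}\le(1+\delta)^{-1}$, so it is tame. Its support lies within $O(\delta)$ of $\partial K$. Since $U^{\mu_K}$ is continuous and tends to zero at infinity, $U^{\mu^\delta}\to U^{\mu_K}$ uniformly as $\delta\to0$.

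Apply Proposition \ref{prop:tame} to $\mu^\delta$, and let $\delta$ tend to zero sufficiently slowly with $N$. We obtain monopoles for which $v_N(x)=|\Phi_N|(Nx)$ converges to $v$ in $L^1_{\loc}$, and uniformly outside any neighborhood of $\partial K$. Their rescaled zeros accumulate only on $\partial K$.

Near $\partial K$ we use that $v_N$ is subharmonic. For fixed $\rho>0$, and uniformly in $x$ within distance $\rho$ of $\partial K$,
\[0\le v_N(x)\le\frac1{|B_\rho|}\int_{B(x,\rho)}v_N\le\sup_{B(x,\rho)}v+o(1).\]
Since $v$ is continuous and vanishes on $K$, the supremum is small when $\rho$ is small. Hence $v_N\to v$ uniformly on $\R^3$.

Finally, by Lemma \ref{lem:profile}(i), the rescaled measure $N^{-1}|d_{A_N}\Phi_N|^2dx$ is $\frac12\Delta(v_N^2)$. It converges to
\[\tfrac12\Delta(v^2)=|\nabla v|^2dx+4\pi\,v\,\mu_K.\]
The last term vanishes because $v=0$ on $K$.
\end{proof}

\appendix

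\section{Distributing the points}

We prove Lemma \ref{lem:disc}. The points are chosen on the unit scale, with their horizontal projections on a lattice, and are then dilated by $N$.

\subsection{Choosing the points}
Divide $\R^3$ into half-open cubes $Q$ of side $s=N^{-1/10}$, parallel to the axes. Round each number $N_a\int_Qf_a$ up or down to an integer $N_a(Q)$, in such a way that $\sum_QN_a(Q)=N_a$. The densities are bounded and compactly supported. So the sum of the $N_a(Q)$ over all $a$ and all cubes in a vertical column is at most
\[C(Ns^2+s^{-1})\le C_3Ns^2.\]

Let $b=c_0N^{-1/2}$, where $4c_0^2C_3\le1$. For large $N$, the base of each column contains at least $s^2/4b^2\ge C_3Ns^2$ points of the lattice $b\,\mathbb Z^2$. We can therefore choose $N_a(Q)$ points labelled $\alpha_a$ in each cube $Q$, so that all the chosen points $x_j$ project to distinct lattice points $\xi_j\in\C$. Put $P_N=\{Nx_j\}$.

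Assertion (i) is clear. The measures $\mu_a^N=N^{-1}\sum_{\beta_j=\alpha_a}\delta_{x_j}$ are supported in a fixed compact set. They converge weakly to $\mu_a$, since $s\to0$ and the total rounding error is $O(s^{-3})=o(N)$. As $v_{P_N}(Nx)=v_{\mu^N}(x)$, assertion (ii) follows.

\subsection{Admissibility}
Let $x\in\R^3$ have projection $\xi$, and let $\xi_i$ be nearest to $\xi$ among the $\xi_j$. All the other $\xi_j$ are at distance at least $b/2$ from $\xi$. Counting lattice points, we get for every $\rho>0$
\begin{equation}\label{eq:latt}
\frac1N\sum_{j\ne i,\ |\xi-\xi_j|<\rho}\frac1{|\xi-\xi_j|}\le\frac{C\rho}{Nb^2}=\frac{C\rho}{c_0^2}.
\end{equation}
The projections of the points of $P_N$ are $c_0N^{1/2}$-separated. Also, \eqref{eq:latt} with $\rho=1$ gives
\[\sum_j\frac1{1+N|\xi-\xi_j|}\le1+\frac C{c_0^2}+\frac{\#P_N}N .\]
This proves condition (a) of Definition \ref{def:adm} for large $N$, with $L$ independent of $N$.

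For condition (b), it suffices by tameness to show that
\begin{equation}\label{eq:unif}
\frac1N\sum_{j\ne i,\ \beta_j=\alpha_a}\frac1{|x-x_j|}\longrightarrow U^{\mu_a}(x)\quad\text{uniformly in }x\in\R^3 .
\end{equation}
Split the kernel $1/|x|$ into $\min(1/|x|,1/\rho)$ and a remainder supported in $B_\rho$. The first part is uniformly continuous and tends to zero at infinity. Its convolution with $\mu_a^N$ therefore converges uniformly to its convolution with $\mu_a$. Omitting the $i$-th term changes this by at most $1/(N\rho)$. The remainder contributes $O(\rho)$ to the left side of \eqref{eq:unif}, by \eqref{eq:latt}, and $O(\rho^2)$ to the right side. Letting $N\to\infty$ and then $\rho\to0$ proves \eqref{eq:unif}. So condition (b) holds for large $N$, with $\epsilon=\frac12\min_a\inf\alpha_a(v_\mu)$. \qed

\end{document}
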